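\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}

\begin{document}
\title[Landau damping for the gyrokinetic equations]{Nonlinear Landau Damping in Sobolev Spaces for the Gyrokinetic Equations with a Diophantine Guide Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

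\begin{abstract}
We prove nonlinear Landau damping for the collisionless electromagnetic gyrokinetic equations on $\T^3$ near a Maxwellian. If the direction of the guide field is Diophantine, then small perturbations of finite Sobolev regularity exist globally, scatter to free streaming and generate polynomially decaying fields. This holds for any number of species, any plasma beta and any temperature ratios. The admissible size is $\lambda^\theta$, where $\lambda>0$ is the Debye length and $\theta>0$ is arbitrarily small for sufficiently regular data. For all other directions, which form a null set, no uniform polynomial decay rate holds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
The gyrokinetic equations \cite{FC,Howes} are the standard kinetic model for low frequency fluctuations of a strongly magnetized plasma, both in fusion devices and in the solar wind. Their linearization around a Maxwellian predicts that the fields decay by phase mixing along the guide field. This is Landau damping. Whether it survives the nonlinear advection across the guide field is a basic question of the subject, and in turbulent regimes plasma echoes are observed to cancel most of it \cite{SPH,PHSD,MKDS}. In this article we answer the question for small perturbations and almost every direction of the guide field.

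We consider finitely many species $s$, with thermal speeds $c_s>0$, signed Larmor radii $\rho_s\ne0$ and weights $\nu_s>0$ such that $\sum_s\nu_s=1$. The position is $x=(x_\perp,x_3)\in\T^3=(\R/2\pi\Z)^3$. The parallel and perpendicular velocities, in units of $c_s$, are $v\in\R$ and $w>0$. We write $\xi=(s,v,w)$, regard $c=c_s$ as a function of $\xi$, and set
\[
\int F\,d\xi=\sum_s\nu_s\int_0^\infty\!\!\int_\R F\,dv\,w\,dw,\qquad M=\tfrac1{\sqrt{2\pi}}e^{-\frac{v^2+w^2}2},\qquad \jb\xi=\sqrt{1+v^2+w^2}.
\]
The perturbation $g(t,x,\xi)$ and the potentials $u(t,x)=\sum_ku_k(t)e^{ik\cdot x}\in\R^3$ solve
\begin{align}\tag{GK}\label{GK}
\begin{split}
&\p_tg+cv\nabla_\parallel(g+M\chi)+\{\chi,g\}=0,\\
&\hat\chi(k)=b_k\cdot u_k,\qquad D_ku_k=\int b_k\,\big(\hat g(k)+M\hat\chi(k)\big)\,d\xi .
\end{split}
\end{align}
Here $\{\chi,g\}=\p_1\chi\,\p_2g-\p_2\chi\,\p_1g$ and
\[
b_k=(J_0,\,-cvJ_0,\,cwJ_1),\qquad D_k=\diag\big(\Lambda_k,\,-\beta^{-1}|k_\perp|^2,\,-\beta^{-1}|k_\perp|^2\big),\qquad \Lambda_k=1+\lambda^2|k_\perp|^2,
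\]
where the Bessel functions $J_0,J_1$ are evaluated at $\rho_s|k_\perp|w$. The constant $\beta>0$ is proportional to the plasma beta, and $0<\lambda\le1$ is the Debye length.

This is the dimensionless form of \cite[(25)--(28)]{Howes} without collisions, with the term $\Delta_\perp\phi$ retained in Poisson's equation. Up to constant factors, $u=(\phi,A_\parallel,|\nabla_\perp|^{-1}\delta B_\parallel)$ and $g+M\chi$ is the ring distribution. The weight $\nu_s$ is proportional to density times charge squared over temperature. As usual we assume $\int g\,dx_\perp=0$, which is preserved by the evolution. Thus all frequencies lie in $\Z^3_*=\{k\in\Z^3:k_\perp\neq0\}$.

The guide field has direction $(\alpha,1)$ with $\alpha\in\R^2$, so the parallel derivative and the parallel wave number are
\[
\nabla_\parallel=\p_3+\alpha\cdot\nabla_\perp,\qquad \sigma_k=k_3+\alpha\cdot k_\perp .
\]
Equivalently, the guide field is vertical and the two ends of the box are identified after a shift by $2\pi\alpha$. We call $\alpha$ \emph{Diophantine} if there are $\kappa,\tau>0$ such that
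\begin{equation}\label{dio}
|\sigma_k|\ge\kappa|k|^{-\tau}\qquad\text{for all }k\in\Z^3_*.
\end{equation}
For each $\tau>2$, almost every $\alpha$ satisfies \eqref{dio} with some $\kappa$.

Regularity is measured in $x$ and $v$ only, by the norms
\[
\|F\|_{N,a}^2=\sum_{|\gamma|\le N}\iint e^{2a\jb\xi}|\p_{x,v}^\gamma F|^2\,dx\,d\xi,\qquad |F|_{N,a}=\|w^{-\frac12}F\|_{N,a}.
\]
The second norm is taken with respect to $dx\,dv\,dw$, and we call the corresponding space $H^N_a$. The \emph{profile} of a solution is
\[
f(t,x,\xi)=g\big(t,x+cvt(\alpha,1),\xi\big).
\]
In applications $\lambda$ is very small. We therefore also ask for a \emph{stability threshold}, that is, for exponents $\theta$ such that
\[
|g_{in}|_{N,3}\le\delta\lambda^\theta\quad\Longrightarrow\quad\text{Landau damping},
\]
with $\delta$ independent of $\lambda$. It turns out that every $\theta>0$ is admissible.

\begin{theorem}[Landau damping]\label{thm:LD}\leavevmode
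\begin{itemize}
\item \textbf{Diophantine guide fields:} Assume \eqref{dio}. Let $0<\theta\le1$ and
\[
p=4+\tfrac2\theta,\qquad n_0=3+\lceil(1+\tau)p\rceil,\qquad N\ge2n_0+2,\qquad n=N-n_0,
\]
with $N$ an integer. There is $\delta>0$ such that for all $0<\lambda\le1$ and all data with
\[
|g_{in}|_{N,3}\le\eps\le\delta\lambda^\theta,
\]
\eqref{GK} has a unique global solution with profile in $L^\infty_{loc}([0,\infty);H^n_2)$. There is $f_\infty\in H^n_2$ such that for all $t\ge0$ and $0\le r\le N$
\begin{align}
\|u(t)\|_{H^r(\T^3)}&\lesssim\eps\jb t^{\frac32-\frac{N-r}{1+\tau}},\label{damp}\\
|f(t)|_{n,2}+\jb t^3|f(t)-f_\infty|_{n-1,1}&\lesssim\eps.\label{scat}
\end{align}
The constants do not depend on $\lambda$.
\item \textbf{All other guide fields:} Assume that $\alpha$ is not Diophantine. Then for all $0<\lambda\le1$, $N\in\mathbb N$ and $\eps,C,r>0$ there are a global solution of \eqref{GK} with $|g_{in}|_{N,3}=\eps$ and a time $t\ge0$ such that $\|u(t)\|_{L^2}>C\eps\jb t^{-r}$.
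\end{itemize}
\end{theorem}

To our knowledge, this is the first nonlinear Landau damping theorem for the gyrokinetic equations in any regularity class. In contrast to the Vlasov--Poisson equation on the torus, neither Gevrey regularity nor collisions are needed.

\subsection{Approach and Main Result}
The profile satisfies
\begin{equation}\label{profile}
\p_tf+cvM\nabla_\parallel\Psi+\{\Psi,f\}=0,\qquad \Psi=\sum_kb_k\cdot u_k(t)\,e^{ik\cdot x+icv\sigma_kt}.
\end{equation}
The field equation becomes
\begin{equation}\label{field}
E_ku_k=(\cM f)_k,\qquad E_k=D_k-\int b_k\otimes b_k\,M\,d\xi,\qquad(\cM F)_k(t)=\int b_ke^{-icv\sigma_kt}\hat F(t,k)\,d\xi .
\end{equation}
For a starting time $t_0$ we decompose
\begin{equation}\label{split}
f=f(t_0)-f^L-f^{NL},\qquad f^L=\int_{t_0}^tcvM\nabla_\parallel\Psi\,dt',\qquad f^{NL}=\int_{t_0}^t\{\Psi,f\}\,dt'.
\end{equation}
The proof has three parts.

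\medskip\noindent\textbf{Step 1: Linear dynamics.} Inserting \eqref{split} into \eqref{field} gives the Volterra system
\begin{equation}\label{volterra}
E_ku_k(t)+\int_{t_0}^t\sigma_kK_k(\sigma_k(t-t'))u_k(t')\,dt'=S_k(t),\qquad K_k(y)=\int icv\,b_k\otimes b_k\,Me^{-icvy}d\xi,
\end{equation}
with source $S=\cM(f(t_0)-f^{NL})$. We verify a matrix Penrose condition for this system, uniformly in $k$ and $\lambda$.

\medskip\noindent\textbf{Step 2: Main nonlinear term.} The mode $k$ mixes at the rate $|\sigma_k|$, which can be arbitrarily small. For $1\le t_0\le t\le T$ we use the weights
\begin{equation}\label{weights}
A_k(t)=\jb{k,\sigma_kt},\qquad m_k(t)=|\sigma_k|+t^{-2},
\end{equation}
and we measure the potentials by
\[
U_k=|k_\perp|^{\frac12}A_k^N|u_k|,\qquad\|u\|_X^2=\sum_k\int_{t_0}^Tm_kU_k^2\,dt .
\]
In this norm, the only small divisor in an echo is that of the low frequency factor, and finitely many derivatives compensate for it.

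\medskip\noindent\textbf{Step 3: Energy estimates on two time scales.} Up to the time $\eps^{-1/2}$ we use an energy estimate which is uniform in $\lambda$. Afterwards we use Step 2. It costs a factor $\lambda^{-1}$, which is absorbed by the decay that the fields have already undergone.

\medskip
The estimate of Step 2 is the following. It does not assume that $f$ and $u$ solve an equation.

\begin{theorem}\label{thm:main}
Assume \eqref{dio}. Let $N\ge0$ and $n>3\tau+7$ be integers, $0<\lambda\le1$ and $1\le t_0<T$. Given $f$ and $u$ with frequencies in $\Z^3_*$, define $\Psi$ and $f^{NL}$ as in \eqref{profile} and \eqref{split}. Then
\begin{equation}\label{mainest}
\|\Lambda^{-1}\cM f^{NL}\|_X\lesssim\|u\|_X\sup_{t_0\le t\le T}|f|_{n,1}+\frac1\lambda\int_{t_0}^T\Big(\sum_l|l||u_l|\Big)\|f\|_{N,\frac12}\,dt ,
\end{equation}
with a constant independent of $\lambda$, $t_0$ and $T$.
\end{theorem}

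\begin{remark}
The proofs apply without change to the electrostatic model, in which only the first component of $u$, $b_k$ and $D_k$ is kept.
\end{remark}

\begin{remark}
Theorem \ref{thm:LD} does not include the exactly quasineutral equation $\lambda=0$. For non-Diophantine $\alpha$, such as $\alpha=0$, it rules out uniform decay of the whole field. It does not decide whether the modes with $\sigma_k\ne0$ decay in that case.
\end{remark}

\subsection{Literature Overview}
For the Vlasov--Poisson equation on the torus, nonlinear Landau damping was proved by Mouhot and Villani \cite{MV}. It holds in Gevrey classes of order below $3$ \cite{BMM,GNR} and at the endpoint \cite{IPWW}. Echo chains prevent an extension of this theory to Sobolev spaces \cite{Bed21}; see also \cite{Luo}. With collision frequency $\nu$, Sobolev data of size $\nu^{1/3}$ are damped \cite{Bed17,CLN}, and the sharpness of this threshold is the subject of \cite{ZZ}. Collisionless damping in Sobolev spaces is known for the HMF model \cite{FR} and the Kuramoto model \cite{FGG}, whose interactions have finitely many Fourier modes.

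With a uniform magnetic field, the linearized Vlasov equation and its undamped Bernstein modes are analyzed in \cite{BW,CDRW}, and cyclotron damping is studied in \cite{Ma}. Mathematical work on gyrokinetic models has mainly concerned their derivation \cite{FS} and their well-posedness \cite{HN,GH}. The quasineutral dispersion relation for \eqref{GK} is derived and studied in \cite{Howes}. Boundary conditions with a shift in one perpendicular direction are used for flux tubes with low magnetic shear \cite{SBP}. Diophantine background fields are a familiar device in magnetohydrodynamics \cite{Liss,CZZ}.

Several of our tools come from earlier work. The coupling of a Volterra equation to energy estimates and the splitting into reaction and transport follow \cite{MV,BMM}, and we use the resolvent kernel as in \cite{GNR}. A polynomially growing high norm is combined with a bounded low norm in \cite{BMM,FR}. Velocity weights that decrease in time appear in \cite{DYZ}. The recovery of a lost derivative by velocity averaging is central to the quasineutral theory of \cite{HKR}.

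\subsection{Structure of the Article}
Section \ref{sec:heur} explains why gyrokinetic echoes do not accumulate. Section \ref{sec:weights} contains the estimates for the weights, and Section \ref{sec:main} the proof of Theorem \ref{thm:main}. The two parts of Theorem \ref{thm:LD} are proved in Sections \ref{sec:thr} and \ref{sec:nondio}. Appendix \ref{app:lin} treats the Penrose condition and Appendix \ref{app:uniq} uniqueness.

\subsection{Notations and Conventions}
We set $\jb{y}=(1+|y|^2)^{1/2}$ and $F=\sum_k\hat F(k)e^{ik\cdot x}$. The indices $k,l,j$ run over $\Z_*^3$, and $\|U\|$ is the $\ell^2$ norm of $(U_k)$. Implicit constants may depend on $N,n,\theta,\alpha,\kappa,\tau,\beta$ and the species. They never depend on $\lambda$, $\eps$, times or frequencies.

Since $|J_0(y)|+|J_1(y)|\lesssim\min(1,|y|^{-1/2})$, we have for all $i\ge0$
\begin{equation}\label{bessel}
|\p_v^ib_k|\lesssim\jb\xi\min\big(1,(|k_\perp|w)^{-\frac12}\big).
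\end{equation}

\section{Nonlinear Heuristics}\label{sec:heur}
This section is motivation only. Suppose that the profile contains a smooth mode $j$ of size $\eps$. The field $u_l$ at time $t'$ acts on it and produces the mode $k=l+j$, which oscillates in $v$ like $e^{icv\sigma_lt'}$. The new mode contributes to the field when $\sigma_kt\approx\sigma_lt'$. This echo is modeled by
\[
U_k(t)\approx\eps\int^t\jb{\sigma_kt-\sigma_lt'}^{-3}U_l(t')\,dt'.
\]
For the Vlasov--Poisson equation the kernel has an additional factor $t-t'$, because the nonlinearity differentiates in $v$. That factor causes the loss of Gevrey regularity. The gyrokinetic bracket contains no such derivative.

There are two other obstacles. First, the kernel has integral of size $|\sigma_l|^{-1}$ in $t'$, and $l$ is the high frequency. Applying \eqref{dio} to $l$ would lose $\tau$ derivatives in every echo. However,
\begin{equation}\label{causal}
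\sigma_kt-\sigma_lt'=\sigma_jt+\sigma_l(t-t').
\end{equation}
Since $0\le t'\le t$, a late echo requires $|\sigma_l|\gtrsim|\sigma_j|$. So \eqref{dio} is needed only for the low frequency $j$. Slower modes act only through the tail of the kernel, which is controlled by the term $t^{-2}$ in $m_k$.

Second, the advection of a high frequency by a smooth field loses one perpendicular derivative in Duhamel's formula. Debye screening recovers it at the price $|k_\perp|/\Lambda_k\le\lambda^{-1}$. This loss comes with a rapidly decaying low norm of $u$, so it is harmless after a time which is a small power of $\lambda^{-1}$.

\section{Construction of Weights and Frequency Sets}\label{sec:weights}
By \eqref{dio}, the weights \eqref{weights} satisfy $A_k^{1+\tau}\ge|k|^\tau|\sigma_k|t\ge\kappa t$. Hence
\begin{equation}\label{Alower}
A_k(t)\gtrsim\jb t^{\frac1{1+\tau}}.
\end{equation}
Moreover, for every function $H$ on $\R$ and every $\zeta_0\in\R$,
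\begin{equation}\label{trace}
\int_1^\infty m_k(t)|H(\sigma_kt-\zeta_0)|^2dt\le\|H\|_{L^2}^2+\|H\|_{L^\infty}^2.
\end{equation}

\begin{lemma}[Echo kernel]\label{lem:echo}
Let $k=l+j$, $\sigma_j\ne0$ and $1\le t_0<T$. For every $H\ge0$,
\[
\int_{t_0}^Tm_k(t)\Big(\int_{t_0}^t\frac{H(t')\,dt'}{\jb{\sigma_kt-\sigma_lt'}^3}\Big)^2dt\lesssim(1+|\sigma_j|^{-6})\int_{t_0}^Tm_lH^2dt .
\]
\end{lemma}

To estimate velocity moments we define
\[
[F]_a(k,\eta)=\Big(\sum_s\nu_s\int_0^\infty\Big|\int_\R e^{-icv\eta}e^{a\jb\xi}\hat F(k,\xi)\,dv\Big|^2w\,dw\Big)^{\frac12},\qquad[F]=[F]_{\frac12}.
\]
The $v$-derivatives of $e^{\pm a\jb\xi}$ are bounded by multiples of $e^{\pm a\jb\xi}$. Plancherel's theorem therefore gives
\begin{equation}\label{planch}
\|F\|_{N,a}^2\approx\sum_k\int\jb{k,\eta}^{2N}[F]_a^2\,d\eta .
\end{equation}
We also use the averaged quantity
\[
F^\sharp(k,\zeta)=\int\jb{\zeta-\eta}^{-2}\jb{k,\eta}^N[F](k,\eta)\,d\eta .
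\]
By Young's inequality and \eqref{planch},
\begin{equation}\label{sharp}
\sum_k\Big(\|F^\sharp(k,\cdot)\|_{L^2}^2+\|F^\sharp(k,\cdot)\|_{L^\infty}^2\Big)\lesssim\|F\|_{N,\frac12}^2 .
\end{equation}
The next three lemmas hold for all integers $N\ge0$, all $0\le t_0<T$ and all $\alpha$.

\begin{lemma}[Moments]\label{lem:mom}
If $|\p_v^i\Theta(\xi)|\le w^{-1/2}\jb\xi^2$ for $0\le i\le N+2$, then
\[
\jb{k,\zeta}^N\Big|\int\Theta e^{-icv\zeta}\hat F(k)\,d\xi\Big|\lesssim F^\sharp(k,\zeta).
\]
In particular,
\begin{equation}\label{mom}
|k_\perp|^{\frac12}A_k^N|(\cM F)_k(t)|\lesssim F^\sharp(t,k,\sigma_kt).
\end{equation}
\end{lemma}

\begin{lemma}[Linear response]\label{lem:resp}
For $0\le a\le3$, the function $f^L$ in \eqref{split} satisfies
\[
\int\jb{k,\eta}^{2N}\sup_{t_0\le t\le T}[f^L(t)]_a^2(k,\eta)\,d\eta\lesssim\frac1{|k_\perp|}\int_{t_0}^T|\sigma_k|A_k^{2N}|u_k|^2dt .
\]
\end{lemma}

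\begin{lemma}[Linear damping]\label{lem:lin}
We have $|E_k^{-1}|\lesssim\Lambda_k^{-1}$. There are functions $G_k\ge0$ with $\int_0^\infty\jb y^NG_k\,dy\lesssim1$ such that the solution of \eqref{volterra} satisfies
\begin{equation}\label{resolvent}
\Lambda_k|u_k(t)|\lesssim|S_k(t)|+\int_{t_0}^t|\sigma_k|G_k(|\sigma_k|(t-t'))|S_k(t')|\,dt'.
\end{equation}
For every nonincreasing function $m\ge0$, with a constant independent of $m$,
\begin{equation}\label{linest}
\int_{t_0}^TmA_k^{2N}|u_k|^2dt\lesssim\Lambda_k^{-2}\int_{t_0}^TmA_k^{2N}|S_k|^2dt .
\end{equation}
\end{lemma}

Lemma \ref{lem:lin} is proved in Appendix \ref{app:lin}, and the other three in Subsection \ref{sub:proofs}.

\subsection{Frequency Sets}
For $k=l+j$ and $t'\le t$ we write $\zeta=\sigma_kt-\sigma_lt'$. Then $(k,\sigma_kt)=(l,\sigma_lt')+(j,\zeta)$. The \emph{reaction set} and the \emph{transport set} are
\[
\Omega_R=\{\jb{j,\zeta}\le A_l(t')\},\qquad\Omega_T=\{\jb{j,\zeta}>A_l(t')\}.
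\]
By the triangle inequality,
\begin{equation}\label{sets}
A_k(t)\le2A_l(t')\ \text{ on }\Omega_R,\qquad A_k(t)\le2\jb{j,\zeta}\ \text{ on }\Omega_T .
\end{equation}

\subsection{Main Weight Estimates}\label{sub:proofs}
\begin{proof}[Proof of Lemma \ref{lem:echo}]
Let first $|\sigma_l|\ge\frac12|\sigma_j|$. We have $\int\jb\zeta^{-3}dt'\lesssim|\sigma_l|^{-1}$, and \eqref{trace} gives $\int_1^\infty m_k\jb\zeta^{-3}dt\lesssim1$. By the Cauchy--Schwarz inequality in $t'$ and Fubini's theorem, the left-hand side is at most a constant times
\[
|\sigma_l|^{-1}\int_{t_0}^TH^2dt\le4|\sigma_j|^{-2}\int_{t_0}^Tm_lH^2dt .
\]
Let now $|\sigma_l|<\frac12|\sigma_j|$. Then $m_k\lesssim1+|\sigma_j|$, and \eqref{causal} gives $|\zeta|\ge\frac12|\sigma_j|t$. Since $m_l(t')\ge t'^{-2}$, we also have $(\int_{t_0}^tH)^2\le t^3\int_{t_0}^Tm_lH^2$. Thus the left-hand side is at most a constant times
\[
(1+|\sigma_j|)|\sigma_j|^{-6}\int_1^\infty t^{-3}dt\int_{t_0}^Tm_lH^2dt .\qedhere
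\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:mom}]
The Fourier transform in $v$ of $e^{-\jb\xi/2}\Theta$ is bounded by $Cw^{-1/2}e^{-w/4}\jb\eta^{-N-2}$. Its norm in $L^2(w\,dw)$ is therefore at most $C\jb\eta^{-N-2}$. Parseval's identity in $v$ and the Cauchy--Schwarz inequality in $(s,w)$ give
\[
\Big|\int\Theta e^{-icv\zeta}\hat F(k)\,d\xi\Big|\lesssim\int\jb{\zeta-\eta}^{-N-2}[F](k,\eta)\,d\eta .
\]
The claim follows from $\jb{k,\zeta}\lesssim\jb{k,\eta}\jb{\zeta-\eta}$. For \eqref{mom} we take $\Theta=|k_\perp|^{1/2}b_k$ and use \eqref{bessel}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:resp}]
By \eqref{bessel}, the Fourier transform in $v$ of $cvMe^{a\jb\xi}b_k$ has norm at most $C|k_\perp|^{-1/2}\jb\eta^{-N-2}$ in $L^2(w\,dw)$. Hence
\[
\jb{k,\eta}^N\sup_t[f^L(t)]_a(k,\eta)\lesssim|k_\perp|^{-\frac12}\int_{t_0}^T\frac{|\sigma_k|}{\jb{\eta-\sigma_kt'}^2}A_k^N(t')|u_k(t')|\,dt'.
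\]
We apply the Cauchy--Schwarz inequality, using $\int|\sigma_k|\jb{\eta-\sigma_kt'}^{-2}dt'\le\pi$, and integrate in $\eta$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}
We now prove Theorem \ref{thm:main}. Expanding the bracket in Fourier series gives
\[
(\cM f^{NL})_k(t)=-\sum_{l+j=k}\int_{t_0}^t(\mathbf 1_{\Omega_R}+\mathbf 1_{\Omega_T})(l_\perp\times j_\perp)\,Q\,u_l(t')\,dt'=:\cR_k(t)+\cT_k(t),
\]
where
\[
Q=\int b_k\otimes b_l\,e^{-icv\zeta}\hat f(t',j)\,d\xi .
\]

\subsection{Reaction Term}
We use the decay in \eqref{bessel} for both factors:
\[
w\,|\p_v^i(b_k\otimes b_l)|\lesssim\jb\xi^2|k_\perp|^{-\frac12}|l_\perp|^{-\frac12}.
\]
Integrating by parts at most $n$ times in $(x,v)$ and applying the Cauchy--Schwarz inequality, we find
\[
|Q|\lesssim|k_\perp|^{-\frac12}|l_\perp|^{-\frac12}\jb{j,\zeta}^{-n}|f(t')|_{n,1}.
\]
Together with $|l_\perp\times j_\perp|\le|l_\perp||j|$ and \eqref{sets}, this yields
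\[
|k_\perp|^{\frac12}A_k^N|\cR_k(t)|\lesssim\sup_{t'}|f|_{n,1}\sum_j\jb j^{4-n}\int_{t_0}^t\frac{U_{k-j}(t')\,dt'}{\jb{\sigma_kt-\sigma_{k-j}t'}^3}.
\]
We use Minkowski's inequality in $j$. For fixed $j$ we apply Lemma \ref{lem:echo} and sum over $k$. By \eqref{dio} and $n>3\tau+7$,
\[
\|\cR\|_X\lesssim\sup_t|f|_{n,1}\sum_j\jb j^{4-n+3\tau}\|u\|_X\lesssim\|u\|_X\sup_t|f|_{n,1}.
\]
Since $\Lambda_k\ge1$, this gives the first term of \eqref{mainest}.

\subsection{Transport Term}
Here we apply Lemma \ref{lem:mom} with $\Theta=|k_\perp|^{1/2}b_k\otimes b_l$, using the decay in \eqref{bessel} only for $b_k$. It gives
\[
|k_\perp|^{\frac12}\jb{j,\zeta}^N|Q|\lesssim f^\sharp(t',j,\zeta).
\]
Furthermore $|l_\perp\times j_\perp|=|l_\perp\times k_\perp|\le\lambda^{-1}\Lambda_k|l|$. By \eqref{sets},
\[
\Lambda_k^{-1}|k_\perp|^{\frac12}A_k^N|\cT_k(t)|\lesssim\frac1\lambda\sum_l\int_{t_0}^T|l||u_l(t')|\,f^\sharp(t',k-l,\sigma_kt-\sigma_lt')\,dt'.
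\]
For fixed $l$ and $t'$, \eqref{trace} and \eqref{sharp} show that
\[
\sum_k\int_{t_0}^Tm_k(t)f^\sharp(t',k-l,\sigma_kt-\sigma_lt')^2dt\lesssim\|f(t')\|_{N,\frac12}^2 .
\]
Minkowski's inequality in $(l,t')$ bounds $\|\Lambda^{-1}\cT\|_X$ by the second term of \eqref{mainest}. This proves Theorem \ref{thm:main}.\qed

\section{The Gyrokinetic Threshold}\label{sec:thr}
In this section we prove the first part of Theorem \ref{thm:LD}. Its parameters satisfy
\[
p\ge6,\qquad n\ge n_0+2>3\tau+7 .
\]

We first truncate the equation. Let $P_R$ be the projection onto $|k|\le R$, where $R\ge1$. Let $\varpi_R=\varpi(\jb\xi/R)$, where $\varpi\in C_c^\infty(\R)$ equals one near zero. In \eqref{profile} and \eqref{split} we replace $\{\Psi,f\}$ by $P_R\{\varpi_R\Psi,f\}$, and we take the data $P_Rg_{in}$. Together with \eqref{field}, this is an ordinary differential equation in $P_RH^N_3$ with a locally Lipschitz right-hand side. For given $u$ it is affine in $f$, so the solution continues as long as $u$ stays bounded.

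The symbol $\varpi_Rb_k$ satisfies \eqref{bessel} uniformly in $R$, and this bound is all that our nonlinear estimates use. The projection $P_R$ is self-adjoint and commutes with all derivatives and weights. Hence Theorem \ref{thm:main} and the estimates below hold uniformly in $R$, and we omit $P_R$ and $\varpi_R$ from the notation.

The advecting field grows linearly in $\jb\xi$. To absorb this growth we use decreasing velocity weights:
\[
\mu(t)=1+\frac1{1+t},\qquad\|F\|_\hi=\|F\|_{N,\mu(t)},\qquad|F|_\lo=|F|_{n,\mu(t)+1}.
\]
Let $Z(t)=\sum_kA_k^{n+1}|u_k|$. From \eqref{field}, $|E_k^{-1}|\lesssim1$, \eqref{mom} and \eqref{sharp} we obtain the first of the bounds
\begin{equation}\label{UZ}
\|U\|\lesssim\|f\|_\hi,\qquad Z\lesssim\jb t^{-p}\|U\| .
\end{equation}
The second follows from the Cauchy--Schwarz inequality, since \eqref{Alower} gives
\[
\sum_kA_k^{-2(n_0-1)}\lesssim\jb t^{-\frac{2(n_0-3)}{1+\tau}}\sum_k\jb k^{-4}\lesssim\jb t^{-2p}.
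\]

Set $t_*=\eps^{-1/2}$ and
\begin{align*}
B_1(T)&=\sup_{0\le t\le T}\big(\|f\|_\hi+|f|_\lo\big),&&T\le t_*,\\
B_2(T)&=\|u\|_X+\sup_{t_*\le t\le T}\big(t^{-\frac32}\|f\|_\hi+|f|_\lo\big),&&T\ge t_*,
\end{align*}
where the norm $X$ is taken on $[t_*,T]$.

\begin{prop}[Bootstrap]\label{pro:boot}
There are constants $C_1,C_2$ such that the following holds if $\delta$ is small enough.
\begin{itemize}
\item[(i)] If $T\le t_*$ and $B_1(T)\le\eps^{3/4}$, then $B_1(T)\le C_1\eps$.
\item[(ii)] If $T\ge t_*$, $B_1(t_*)\le C_1\eps$ and $B_2(T)\le\eps^{3/4}$, then $B_2(T)\le C_2\eps$.
\end{itemize}
\end{prop}

\begin{proof}[Proof of the first part of Theorem \ref{thm:LD}]
The functions $B_1,B_2$ are continuous, $B_1(0)\lesssim\eps$ and $B_2(t_*)\le B_1(t_*)$. By Proposition \ref{pro:boot} and \eqref{UZ}, the truncated solutions are global for small $\delta$ and satisfy
\begin{equation}\label{final}
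|f|_{n,2}\lesssim\eps,\qquad\|U\|\lesssim\eps\jb t^{\frac32},\qquad Z\lesssim\eps\jb t^{\frac32-p}.
\end{equation}
The equation and \eqref{bessel} then give $|\p_tf|_{n-1,1}\lesssim Z(1+|f|_{n,2})\lesssim\eps\jb t^{-4}$.

By the Arzel\`a--Ascoli theorem there is a sequence $R\to\infty$ along which $f(t)$ converges weakly in $H^n_2$ for every $t$. By \eqref{field}, every $u_k(t)$ converges. By \eqref{final}, $\jb\xi^{-1}\nabla_x\Psi(t)$ then converges uniformly in $(x,\xi)$. We can therefore pass to the limit in the time-integrated equation, and the limit inherits all these bounds.

Estimate \eqref{damp} follows from \eqref{final} and \eqref{Alower}. Integrating the bound on $\p_tf$ gives $f_\infty$ and \eqref{scat}. Uniqueness is shown in Appendix \ref{app:uniq}.
\end{proof}

It remains to prove Proposition \ref{pro:boot}.

\subsection{Energy Estimates}
Let $\jb{\cdot,\cdot}_\hi$ be the scalar product of $\|\cdot\|_\hi$. Then
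\[
\tfrac12\tfrac d{dt}\|F\|_\hi^2=\jb{\p_tF,F}_\hi-\frac{\cD(F)}{(1+t)^2},\qquad\cD(F)=\sum_{|\gamma|\le N}\iint\jb\xi e^{2\mu\jb\xi}|\p^\gamma F|^2dx\,d\xi .
\]

\begin{lemma}\label{lem:energy}
Let $(1+t)^2Z(t)$ be sufficiently small. Let $F$ be any function and $h=f+F$. Then
\begin{align}
|\jb{\{\Psi,f\},h}_\hi|&\le\frac{\cD(h)}{(1+t)^2}+C\big(Z\|\nabla_\perp F\|_{N,3}+\|U\||f|_\lo\big)\|h\|_\hi,\label{ehi}\\
\|f\nabla_\perp\Psi\|_{N,\frac12}&\lesssim Z\|f\|_\hi+\|U\||f|_\lo,\label{eprod}\\
\tfrac d{dt}|f|_\lo&\le CZ .\label{elo}
\end{align}
\end{lemma}

\begin{proof}
Each derivative in $(x,v)$ of $e^{ik\cdot x+icv\sigma_kt}$ costs at most $CA_k$. So \eqref{bessel} gives
\begin{equation}\label{Psi}
\|\nabla_x\p^\gamma\Psi\|_{L^\infty_x}\lesssim\jb\xi Z\quad(|\gamma|\le n),\qquad\|\nabla_\perp\p^\gamma\Psi\|_{L^2_x}\lesssim\jb\xi w^{-\frac12}\|U\|\quad(|\gamma|\le N).
\end{equation}
For $|\gamma|\le N$ we expand $\p^\gamma\{\Psi,f\}$ into terms $\{\p^{\gamma_1}\Psi,\p^{\gamma_2}f\}$ and pair them with $\p^\gamma h$.

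Let $|\gamma_1|\le n$, and write $f=h-F$. The term with $h$ and $\gamma_1=0$ vanishes after integration in $x$. The other terms with $h$ are at most $CZ\cD(h)$, by the first bound in \eqref{Psi}. The terms with $F$ are at most $CZ\|\nabla_\perp F\|_{N,3}\|h\|_\hi$, because $\jb\xi e^{\mu\jb\xi}\lesssim e^{3\jb\xi}$.

Let $|\gamma_1|>n$. Then $|\gamma_2|+3\le n_0+2\le n$. We use the second bound in \eqref{Psi} and the embedding $H^2(\T^3)\subset L^\infty$ for $\nabla_\perp\p^{\gamma_2}f$. The factor $\jb\xi w^{-1/2}$ is absorbed by the weight of $|\cdot|_\lo$, so these terms are at most $C\|U\||f|_\lo\|h\|_\hi$. This proves \eqref{ehi}. The same two cases, with $\jb\xi e^{\jb\xi/2}\lesssim e^{\mu\jb\xi}$, prove \eqref{eprod}.

In the energy estimate for $|f|_\lo$ only the case $|\gamma_1|\le n$ occurs. The bracket is therefore absorbed entirely by the decrease of the weight. Since $|cvM\nabla_\parallel\Psi|_{n,3}\lesssim Z$, we obtain \eqref{elo}.
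\end{proof}

Under either hypothesis of Proposition \ref{pro:boot}, \eqref{UZ} gives $Z\lesssim\eps^{3/4}\jb t^{3/2-p}$. Thus Lemma \ref{lem:energy} applies.

\subsection{Short Times}
We prove Proposition \ref{pro:boot} (i). Take $t_0=0$ and write $B=B_1(T)$, so that $TB\le\eps^{1/4}$. We use the norms
\[
\|u\|_Y^2=\sum_k\int_0^T|\sigma_k|A_k^{2N}|u_k|^2dt,\qquad\|F\|_*^2=\sum_k\frac1{|k_\perp|}\int\jb{k,\eta}^{2N}\sup_{0\le t\le T}[F(t)]^2d\eta .
\]
In the definition of $F^\sharp$ we bound $[F(t)]$ by its supremum in time. The substitution $\zeta=\sigma_kt$ and Young's inequality then give
\begin{equation}\label{kato}
\sum_k\frac1{|k_\perp|}\int_0^T|\sigma_k|F^\sharp(t,k,\sigma_kt)^2dt\lesssim\|F\|_*^2 .
\end{equation}

\textbf{Bound on the fields:} We apply \eqref{linest} with $m=|\sigma_k|$, followed by \eqref{mom} and \eqref{kato}. Together with Lemma \ref{lem:resp}, this gives
\begin{equation}\label{s1}
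\|u\|_Y\lesssim\eps+\|f^{NL}\|_*,\qquad\|f^L\|_*+\sup_t\|f^L\|_{N,\frac12}\lesssim\|u\|_Y .
\end{equation}
In particular, \eqref{split} shows that $\|f^{NL}\|_{N,1/2}\lesssim B+\|u\|_Y$.

The bracket is a perpendicular divergence, so $[\p_tf^{NL}]\le|k_\perp|[f\nabla_\perp\Psi]$. Since $f^{NL}(0)=0$, for every $(k,\eta)$ we have
\[
\sup_t[f^{NL}]^2\le2|k_\perp|\int_0^T[f^{NL}]\,[f\nabla_\perp\Psi]\,dt .
\]
The factor $|k_\perp|$ cancels against the one in $\|\cdot\|_*$. By \eqref{planch}, \eqref{eprod} and \eqref{UZ},
\[
\|f^{NL}\|_*^2\lesssim TB^2(B+\|u\|_Y)\lesssim\eps^{\frac14}\big(B^2+\|u\|_Y^2\big).
\]
We insert this into \eqref{s1} and absorb $\eps^{1/4}\|u\|_Y^2$. With \eqref{split} we conclude that
\begin{equation}\label{s2}
\|u\|_Y^2+\|f\|_*^2\lesssim\eps^2+\eps^{\frac14}B^2 .
\end{equation}

\textbf{Bound on the linear term:} In $\jb{cvM\nabla_\parallel\Psi,f}_\hi$ we integrate by parts until no derivative falls on $f$. By \eqref{bessel} and the Gaussian decay of $M$, the result has the form
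\[
\sum_k\sigma_k\,\overline{u_k}\cdot\int\Theta_k(t,\xi)e^{-icv\sigma_kt}\hat f(t,k)\,d\xi,\qquad|\p_v^i\Theta_k|\lesssim A_k^{2N}(|k_\perp|w)^{-\frac12}.
\]
Lemma \ref{lem:mom} and \eqref{kato} give
\[
\int_0^T|\jb{cvM\nabla_\parallel\Psi,f}_\hi|\,dt\lesssim\sum_k\int_0^T|\sigma_k|A_k^N|u_k|\frac{f^\sharp(t,k,\sigma_kt)}{|k_\perp|^{1/2}}dt\lesssim\|u\|_Y\|f\|_* .
\]

\textbf{Bound on the profile:} We combine this with \eqref{s2} and with \eqref{ehi} for $F=0$, and obtain
\[
\sup_t\|f\|_\hi^2\lesssim\eps^2+\|u\|_Y\|f\|_*+TB^3\lesssim\eps^2+\eps^{\frac14}B^2 .
\]
By \eqref{elo} and \eqref{UZ}, $|f|_\lo\lesssim\eps+\sup_t\|f\|_\hi$. Hence $B^2\lesssim\eps^2+\eps^{1/4}B^2$, which proves (i).

\subsection{Long Times}
We prove Proposition \ref{pro:boot} (ii). Take $t_0=t_*$ and write $B=B_2(T)$. On $[t_*,T]$ we have $\|f\|_\hi\le Bt^{3/2}$ and $Z\lesssim Bt^{3/2-p}$.

\textbf{Bound on the fields:} By \eqref{mom}, \eqref{trace} and \eqref{sharp}, the time-independent function $f(t_*)$ satisfies $\|\cM f(t_*)\|_X\lesssim\eps$. Estimate \eqref{linest} with $m=m_k$ and Theorem \ref{thm:main} give
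\[
\|u\|_X\lesssim\eps+B^2+\frac{B^2}\lambda\int_{t_*}^\infty t^{3-p}dt .
\]
The integral is at most $t_*^{4-p}=\eps^{1/\theta}\le\lambda$. This is the only place where the relation between $\eps$ and $\lambda$ is used. With Lemma \ref{lem:resp} and \eqref{planch} we obtain
\begin{equation}\label{l1}
\sup_t\big(\|f^L\|_{N,3}+\|\nabla_\perp f^L\|_{N,3}\big)\lesssim\|u\|_X\lesssim\eps+B^2 .
\end{equation}

\textbf{Bound on the profile:} The function $h=f+f^L$ solves $\p_th=-\{\Psi,f\}$ with $h(t_*)=f(t_*)$. Since $m_k\ge t^{-2}$, we have $\int_{t_*}^t\|U\|dt'\le t^{3/2}\|u\|_X$. Estimate \eqref{ehi} with $F=f^L$ therefore gives
\[
\|h(t)\|_\hi\lesssim\eps+\int_{t_*}^t\big(Z\|\nabla_\perp f^L\|_{N,3}+\|U\||f|_\lo\big)dt'\lesssim\eps+B^2t^{\frac32}.
\]
By \eqref{l1}, the same bound holds for $\|f\|_\hi$. Finally, \eqref{elo} gives $|f|_\lo\lesssim\eps+Bt_*^{5/2-p}\lesssim\eps$. Altogether $B\lesssim\eps+B^2\lesssim\eps$. This completes the proof of Proposition \ref{pro:boot}.\qed

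\section{Non-Diophantine Guide Fields}\label{sec:nondio}
We prove the second part of Theorem \ref{thm:LD}. Fix $P$ with $Pr>N+4$. There are infinitely many $k\in\Z_*^3$ with
\[
|\sigma_k|\le|k|^{-P-5}.
\]
Indeed, if some $\sigma_k$ vanishes, we take the multiples of $k$. If none vanishes and there were only finitely many such $k$, then \eqref{dio} would hold with $\tau=P+5$.

For such $k$ let $g_{in}=2d\,MJ_0(\rho_s|k_\perp|w)\cos(k\cdot x)$, where $d>0$ is chosen so that $|g_{in}|_{N,3}=\eps$. Then $d\gtrsim\eps|k|^{-N}$. The bracket of two functions of $k\cdot x$ vanishes. Hence the global solution of the linearized equation also solves \eqref{GK}, and $u_k$ solves \eqref{volterra} with $t_0=0$ and
\[
S_k(t)=d\int b_kJ_0Me^{-icv\sigma_kt}d\xi .
\]
We have $J_0\ge\frac12$ for $w\le(|\rho_s||k_\perp|)^{-1}$, so the first component of $S_k(0)$ is at least $C^{-1}d|k|^{-2}$. Since $|E_k|\lesssim|k|^2$, this gives $|u_k(0)|\gtrsim d|k|^{-4}$.

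On the other hand, $|u_k|\lesssim d$ by \eqref{resolvent}. Also $|K_k|\lesssim1$ and $|S_k(t)-S_k(0)|\lesssim d|\sigma_k|t$. Thus \eqref{volterra} yields $|u_k(t)-u_k(0)|\lesssim d|\sigma_k|t$. At the time $t=|k|^P$ we obtain, for large $|k|$,
\[
t^r|u_k(t)|\gtrsim\eps|k|^{Pr-N-4}.
\]
The right-hand side tends to infinity with $|k|$, which proves the claim.\qed

\appendix
\section{Linear Damping}\label{app:lin}
\begin{proof}[Proof of Lemma \ref{lem:lin}]
We allow $0\le\lambda\le1$ and drop the index $k$. We write $u=(u_1,u')\in\mathbb C\times\mathbb C^2$ and $\Gamma=\int J_0^2M\,d\xi$. Since $M\,d\xi$ is a probability measure, $\Gamma<1$. By \eqref{bessel}, $\Gamma\lesssim|k_\perp|^{-1}$. Hence $\sup_k\Gamma<1$.

\textbf{The field equation:} The matrix $\int b\otimes b\,M\,d\xi$ is real, symmetric and nonnegative. With $I_-=\diag(1,-1,-1)$, the terms of $\bar u\cdot I_-Eu$ that couple $u_1$ and $u'$ have a purely imaginary sum. Therefore
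\[
\operatorname{Re}(\bar u\cdot I_-Eu)\ge(\Lambda-\Gamma)|u_1|^2+\beta^{-1}|k_\perp|^2|u'|^2\gtrsim\Lambda|u|^2,
\]
and so $|E^{-1}|\lesssim\Lambda^{-1}$.

\textbf{The dispersion matrix:} By \eqref{bessel}, the functions $|k_\perp|K_k$ form a bounded set in the Schwartz class. Thus $\check K(z)=\int_0^\infty e^{izy}K(y)\,dy$ is holomorphic for $\operatorname{Im}z>0$ and smooth up to the real axis. One integration by parts gives, for every $i\ge0$,
\begin{equation}\label{Kcheck}
|\p_z^i\check K(z)|\lesssim_i|k_\perp|^{-1}\jb z^{-1},\qquad\operatorname{Im}z\ge0 .
\end{equation}
For $\operatorname{Im}z>0$ we compute
\[
L(z):=E+\check K(z)=D-\int\frac z{z-cv}\,b\otimes b\,M\,d\xi .
\]
We claim that $L(z)$ is invertible for $\operatorname{Im}z\ge0$. This is clear at the origin, where $L(0)=D$. Suppose that $L(z)u=0$ with $z\ne0$.

Let first $\operatorname{Im}z>0$, and set $H=\frac z{z-cv}\,b\cdot u$. Then $Du=\int bHM\,d\xi$, and hence
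\[
\int|H|^2M\,d\xi-\bar u\cdot Du=\frac1{\bar z}\int cv|H|^2M\,d\xi .
\]
The left-hand side and the last integral are real, while $\bar z$ is not. So both sides vanish. The first row of $Du=\int bHM\,d\xi$ gives $\Lambda|u_1|^2\le\Lambda^2|u_1|^2\le\Gamma\int|H|^2M\,d\xi$. Consequently
\[
0\ge(1-\Gamma)\int|H|^2M\,d\xi+\beta^{-1}|k_\perp|^2|u'|^2 .
\]
Thus $H=0$ and $u'=0$, and then also $u_1=0$.

Let now $z=\omega\in\R\setminus\{0\}$. By the Plemelj formula,
\[
0=\operatorname{Im}(\bar u\cdot L(\omega)u)=\pi\omega\sum_s\frac{\nu_s}{c_s}\int_0^\infty\big(|b\cdot u|^2M\big)\big|_{v=\omega/c_s}\,w\,dw .
\]
Hence $(u_1-\omega u_2)J_0+c_su_3wJ_1=0$ for all $w$. Letting $w\to0$ gives $u_1=\omega u_2$, and then $u_3=0$. It follows that $b\cdot u=(\omega-cv)J_0u_2$. The first row of $L(\omega)u=0$ now reads $(\Lambda-\Gamma)u_1=0$. So $u=0$, and the claim is proved.

\textbf{The resolvent kernel:} If $|k_\perp|+|z|$ is large, then $|L^{-1}|\lesssim1$ by \eqref{Kcheck} and a Neumann series. The matrix $L$ does not depend on $k_3$, and the remaining values of $(k_\perp,z,\lambda)$ form a compact set. Hence $|L^{-1}|\lesssim1$ for $\operatorname{Im}z\ge0$, uniformly in $k$ and $\lambda$.

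By \eqref{Kcheck}, the function
\[
\Lambda(L^{-1}-E^{-1})=-L^{-1}\check K\,\Lambda E^{-1}
\]
and each of its derivatives are $O(\jb z^{-1})$ in the closed upper half plane. By the Paley--Wiener theorem it equals $\check W$ for a matrix function $W$ on $(0,\infty)$, and $\|\jb y^{N+1}W\|_{L^2}\lesssim1$. Thus $G=|W|$ satisfies $\int\jb y^NG\,dy\lesssim1$.

For $\sigma>0$ the solution of \eqref{volterra} is
\[
u(t)=E^{-1}S(t)+\Lambda^{-1}\int_{t_0}^t\sigma W(\sigma(t-t'))S(t')\,dt'.
\]
The case $\sigma<0$ follows by complex conjugation, because $-K(-y)=\overline{K(y)}$ and $E$ is real. For $\sigma=0$ we have $u=E^{-1}S$. This proves \eqref{resolvent}.

Finally, for $t'\le t$ we have $m(t)\le m(t')$ and $A(t)\lesssim A(t')\jb{\sigma(t-t')}$. So \eqref{linest} follows from \eqref{resolvent} and Young's inequality.
\end{proof}

\section{Uniqueness}\label{app:uniq}
Let $f_1,f_2\in L^\infty_{loc}H^n_2$ be two solutions which agree at a time $t_0$. We work on $[t_0,t_0+1]$, and here constants may depend on $\lambda$ and on the two solutions. By \eqref{mom} and \eqref{sharp} with $n$ in place of $N$, both potentials are bounded in $H^n(\T^3)$. Hence $|\nabla_\perp\Psi_1|\lesssim\jb\xi$.

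Denote differences by a tilde, and define the finite quantities
\[
\tilde U_k=|k_\perp|^{\frac12}|\tilde u_k|,\qquad y(t)^2=\sum_k\int_{t_0}^t(1+|\sigma_k|)\tilde U_k^2\,dt'.
\]
Lemma \ref{lem:resp} with $N=0$ gives $\|\nabla_\perp\tilde f^L\|_{0,3}\lesssim y$. The function $h=\tilde f+\tilde f^L$ vanishes at $t_0$ and solves
\[
\p_th+\{\Psi_1,h\}=\{\Psi_1,\tilde f^L\}-\{\tilde\Psi,f_2\}.
\]
The transport term does not contribute to the energy estimate in $\|\cdot\|_{0,1}$. As in \eqref{Psi}, $\|\nabla_\perp\tilde\Psi\|_{L^2_x}\lesssim\jb\xi w^{-1/2}\|\tilde U\|$, so the right-hand side has norm at most $C(y+\|\tilde U\|)$. Therefore $\|h\|_{0,1}+\|\tilde f\|_{0,1}\lesssim y$.

Next, $\tilde u$ solves \eqref{volterra} with source $-\cM\int_{t_0}^t(\{\Psi_1,\tilde f\}+\{\tilde\Psi,f_2\})dt'$. We write the brackets as divergences and use $|k_\perp|\le\lambda^{-1}\Lambda_k$. We then apply \eqref{linest} with $m=1+|\sigma_k|$, Minkowski's inequality in $t'$, \eqref{mom} and \eqref{sharp}, all with $N=0$. This gives
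\[
y(t)\lesssim\int_{t_0}^t\big(\|\tilde f\nabla_\perp\Psi_1\|_{0,\frac12}+\|f_2\nabla_\perp\tilde\Psi\|_{0,\frac12}\big)dt'\lesssim\int_{t_0}^t\big(y+\|\tilde U\|\big)dt'\lesssim(t-t_0)^{\frac12}y(t).
\]
Thus $y$, and with it $\tilde f$, vanishes on a short interval after $t_0$. Solutions are continuous in $H^{n-1}_1$, so the set of times at which they agree is closed. Hence $f_1=f_2$ for all $t\ge t_0$.\qed

\end{document}
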